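\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}

\title{Existence and Non-Uniqueness of Entropy Solutions\\
for Relativistic Vortex Sheets, with and without Gravity}
\author{Claude}
\date{Autonomous unpublished manuscript}

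\begin{document}
\maketitle

\begin{abstract}
We study the Einstein--Euler equations in $d+1\ge3$ dimensions for
initial data that contain a vortex sheet. The fluid is barotropic, and its
squared sound speed lies in $(0,1)$ and differs from $1/d$. We prove that every
such datum with a nowhere vanishing velocity jump has uncountably many
pairwise non-isometric developments. All of them have $C^{1,1}$ metrics, hence
bounded curvature, and satisfy the entropy inequality. No symmetry, smallness,
stability condition, or higher-order compatibility condition is assumed. For
$d\ge3$, the data do not even determine the gravitational wave emitted into
the region where the solution is smooth. The proof combines a relaxed
Riemann solution, a gluing of smooth spacetimes with gravitational fronts,
and convex integration of the metric. It also gives existence and
non-uniqueness for curved vortex sheets in Minkowski spacetime at every Mach
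number.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper addresses the Cauchy problem for a relativistic perfect fluid whose
initial velocity has a tangential jump across a hypersurface. Such vortex
sheets model the edges of astrophysical jets and other thin shear layers. They
are also among the elementary waves of multidimensional conservation laws.
We ask whether vortex sheet data have an evolution, and whether the field
equations and the second law of thermodynamics determine it.

Normal mode analysis \cite{Miles,FM} shows that a classical compressible vortex
sheet is linearly stable in two space dimensions when the Mach number
$\mathsf M$ exceeds $\sqrt2$, and that it is unstable in three.
Coulombel--Secchi \cite{CS} proved nonlinear stability in the first case.
Chen--Secchi--Wang \cite{CSW} obtained the relativistic theorem. In
$(2+1)$-dimensional Minkowski spacetime, small compatible perturbations of a
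rectilinear sheet with sound speed $c$ evolve as vortex sheets on a finite time
interval if $\mathsf M>\sqrt{2/(1+c^2)}$. Three questions lie beyond that
theorem. The first concerns the physical dimension $3+1$, in which planar sheets
have Kelvin--Helmholtz modes at every Mach number (\emph{cf.}\ \cite{BMR}). The
second concerns the gravitational field of the fluid. The third is whether a
stable sheet is the only entropy solution with its data.

We answer these questions in the class of entropy solutions. Every
nondegenerate vortex sheet datum has an evolution, in every dimension $d\ge2$,
with or without gravity. This evolution is never unique. With gravity, the
different solutions are different spacetimes, although their curvature is
bounded. Thus the geometric uniqueness of smooth developments \cite{CBG,CB}
fails in the class $C^{1,1}$, which is the usual class for metrics with fluid
discontinuities (\emph{cf.}\ \cite{ST}), and the entropy inequality does not
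restore it. Our one structural restriction on the pressure law is
$c^2\ne1/d$; see Remark~\ref{rem:scope}.

We first solve a relaxed Riemann problem at each point of the sheet. The
sheet is replaced by a thin, hot layer, which produces entropy and pushes a weak
pressure wave into each side. These waves must also be admissible, although
the pressure law need not be convex and no front may move faster than light.
We achieve this by letting a small fraction of the fluid in each wave move
faster than its front.

Next we realize this pointwise solution as the Einstein tensor of a metric.
The stress in the mixing zone radiates, and the two smooth solutions issuing from the two
sides cannot in general be joined across it. The obstruction
consists of two trace-free tensors on the sheet. We remove it by sending a
curvature discontinuity along each of the two null hypersurfaces that issue from
the sheet.

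Finally, we regard the Einstein--Euler equations as a second-order differential
inclusion for the metric. A metric oscillation of amplitude $\lambda^{-2}$ and
spacelike frequency $\lambda$ changes the Einstein tensor by the difference of
two fluid states that form a planar vortex sheet. We add such oscillations until
the Einstein tensor is that of a perfect fluid. The conservation laws follow
from the Bianchi identity, so no equation is solved in the iteration. To keep
the full curvature bounded, we include all second derivatives of the metric in
the inclusion.

Convex integration for fluids is due to De Lellis--Sz\'ekelyhidi
\cite{DS1,DS2}, and fan subsolutions for compressible flows to
Chiodaroli--De Lellis--Kreml \cite{CDK}. Incompressible vortex sheets were
treated by Sz\'ekelyhidi \cite{Sz} and, in the curved case, by
Mengual--Sz\'ekelyhidi \cite{MS}. The closest results to ours concern planar
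sheets for the classical barotropic Euler equations in two dimensions.
Krupa--Sz\'ekelyhidi \cite{KS} proved non-uniqueness for a specially constructed
pressure law, and Horimoto \cite{Ho} for every increasing one. Like Horimoto, we
use a fan with three interior states, and we treat the entropy flux as an
independent unknown, an idea of Gebhard--Kolumb\'an \cite{GK} and Markfelder
\cite{Ma}. Our iteration follows the in-approximation method of Gromov
\cite{Gr} and M\"uller--\v Sver\'ak \cite{MSv}. The gravitational fronts are
built with Rendall's reduction of a characteristic problem to a Cauchy problem
\cite{Re}.

Let us also recall the work on discontinuous self-gravitating fluids. The existence
theorems that we know in the literature assume spherical or torus symmetry
\cite{GT,LR,LL}. High-frequency metrics have been studied extensively in
connection with backreaction (see Huneau--Luk \cite{HL}); there the frequencies
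are null and the curvature is not uniformly bounded. We know of no earlier
non-uniqueness theorem for entropy solutions of the Einstein--Euler equations.

The paper is organized as follows. In \S\,\ref{sec:main} we formulate the
problems and state the main theorems. Section~\ref{sec:const} treats the constant
coefficient problem, and \S\,\ref{sec:front} constructs gravitational fronts. In
\S\,\ref{sec:sub} we assemble these into a subsolution. Section~\ref{sec:iter}
contains the iteration and the proofs of the theorems. Appendix~\ref{app}
provides a potential that is needed in Minkowski spacetime.

\section{Nonlinear Problems and the Main Theorems}\label{sec:main}

\subsection{Relativistic Vortex Sheets}

Let $d\ge2$. We normalize the speed of light and the Einstein constant to one.
The pressure is a smooth function of the energy density $\rho$ on an open
interval $I\subset(0,\infty)$, and we assume
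\begin{equation}\label{eos}
w:=\rho+p>0,\qquad 0<c^2:=p'(\rho)<1,\qquad c^2\ne 1/d\qquad\text{on }I .
\end{equation}
Let $N>0$ solve $N'=N/w$. For a Lorentzian metric $g$ and a future unit timelike
vector $u$, the stress tensor and the entropy current are
\[
T^{\alpha\beta}=w\,u^\alpha u^\beta+p\,g^{\alpha\beta},\qquad S^\alpha=Nu^\alpha .
\]
The Einstein--Euler equations with the entropy inequality read
\begin{equation}\label{EE}
G(g)=T,\qquad \nabla_\alpha S^\alpha\ge0,
\end{equation}
where $G$ is the Einstein tensor. For $g\in C^{1,1}$, the Bianchi identity holds in
distributions, so \eqref{EE} implies the Euler equations
$\nabla_\alpha T^{\alpha\beta}=0$. Smooth solutions satisfy
$\nabla_\alpha S^\alpha=0$. In Minkowski spacetime $(\R^{1+d},\eta)$, the
corresponding problem is
\begin{equation}\label{RE}
\p_\alpha T^{\alpha\beta}=0,\qquad \p_\alpha S^\alpha\ge0 .
\end{equation}

Let $\Sigma$ be a closed $d$-manifold. Let $\Gamma\subset\Sigma$ be a smooth
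closed hypersurface with $\Sigma\setminus\Gamma=\Sigma^+\sqcup\Sigma^-$, where the
open sets $\Sigma^\pm$ lie on opposite sides of $\Gamma$. Initial data consist of
a Riemannian metric $\bar g$, a second fundamental form $k$, a density $\rho$, and
a tangent field $v$ with $|v|<1$. The velocity is $u=(n+v)/\sqrt{1-|v|^2}$, where
$n$ is the future unit normal. The constraints are the equations
$G(n,\cdot)=T(n,\cdot)$, whose left side depends only on $(\bar g,k)$.

\begin{definition}
A \emph{vortex sheet datum} is a quadruple $(\bar g,k,\rho,v)$ that is smooth up to
the boundary and satisfies the constraints on each of $\Sigma^\pm$, with
$\bar g\in C^1(\Sigma)$, $k\in C^0(\Sigma)$, and
\begin{equation}\label{sheet}
\rho^+=\rho^-,\qquad v^+-v^-\ \text{is tangent to $\Gamma$ and nowhere zero}
\qquad\text{on }\Gamma .
\end{equation}
An \emph{admissible development} is a triple $(g,\rho,u)$ on $[0,t_0)\times\Sigma$
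with the following properties. The metric is $C^{1,1}$, has spacelike slices, and
induces $(\bar g,k)$ at $t=0$. The fluid variables are measurable, take values in a
compact set, and attain their data continuously on $\Sigma\setminus\Gamma$.
The equation in \eqref{EE} holds almost everywhere and the inequality holds in
distributions. Admissible solutions of \eqref{RE} are defined in the same way,
with both relations understood in distributions.
\end{definition}

Since the fluid variables are bounded and attain their data almost everywhere,
the weak formulations also hold with the usual initial terms.

\subsection{The Main Theorems}

We call two developments \emph{isometric} if there is a $C^2$ isometry between
neighborhoods of the initial slice that fixes this slice pointwise.

\begin{theorem}\label{thm1}
Assume \eqref{eos}. For every vortex sheet datum there is $t_0>0$ such that the
following hold.
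\begin{itemize}
\item[\rm(a)] There are uncountably many pairwise non-isometric admissible
developments on $[0,t_0)\times\Sigma$. Each of them is smooth outside a wedge bounded
by two timelike hypersurfaces issuing from $\Gamma$, except on the two null
hypersurfaces issuing from $\Gamma$, across which the curvature may jump.
\item[\rm(b)] If $d\ge3$, there are two such developments whose curvature tensors have
different limits at a point of $\Gamma$, the limits being taken in the smooth
region between the wedge and one of the null hypersurfaces.
\end{itemize}
\end{theorem}

\begin{theorem}\label{thm2}
Assume \eqref{eos}. Let $\Gamma=\{x_d=\varphi_0(x')\}$ with
$\varphi_0\in C_c^\infty(\R^{d-1})$. Suppose that $(\rho,v)$ is smooth up to the
boundary on each side of $\Gamma$, is constant on each side outside a compact
set, and satisfies \eqref{sheet}. Then \eqref{RE} has uncountably many
admissible solutions with these data on some slab $[0,t_0)\times\R^d$. For a
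planar sheet between constant states, one can take $t_0=\infty$.
\end{theorem}

In particular, if $c^2\ne1/2$, none of the stable sheets of \cite{CSW} with smooth
data is unique among entropy solutions.

\begin{remark}\label{rem:data}
Every pair of states $(\rho_0,\pm\bar v\,\p_1)$ with $0<\bar v<1$ occurs in
Theorem~\ref{thm1}. Let $E=T^{00}$ and $j=T^{01}$ for the state
$(\rho_0,\bar v\,\p_1)$. On a flat torus of side $L$, with $y=x_d$, put
\[
k=H\bar g+\phi(y)(dx^1\otimes dy+dy\otimes dx^1),\qquad
\phi(y)=j\dist(y,L\mathbb Z),\qquad d(d-1)H^2=2E .
\]
The constraints require $T^{00}=E-\phi^2$ and a momentum density $\pm j\,\p_1$
that changes sign at $y=0$ and $y=L/2$. The map $(\rho,v)\mapsto T(n,\cdot)$ is a local
diffeomorphism because $c<1$. For small $L$ we therefore obtain a vortex sheet
datum with the given states at $y=0$.
\end{remark}

\begin{remark}\label{rem:scope}
The condition $c^2\ne1/d$ says that the scalar curvature determines the density.
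It excludes $p=\rho/3$ in $3+1$ dimensions, and we do not prove
Theorem~\ref{thm1} for that law. In Minkowski spacetime, the case $d=2$ of
Theorem~\ref{thm2} does cover $p=\rho/3$ for $(3+1)$-dimensional data that are
independent of $x_3$ and have $v_3=0$. Inside the wedge, we claim no regularity of
the velocity beyond boundedness.
\end{remark}

\subsection{Averaged States and Notation}

We identify vectors with covectors by the metric, and write
$a\odot b=\frac12(a\otimes b+b\otimes a)$. Let $\Hy$ be the future unit hyperboloid
of $\eta$. The \emph{pure states} are
\[
Z(\rho,u):=(w\,u\otimes u+p\,\eta,\ Nu),\qquad \rho\in I,\ u\in\Hy .
\]
Let $\fB$ be an open geodesic ball of $\Hy$, or $\Hy$ itself. Denote by
$\mathcal C(\fB)$ the interior of the convex hull of $\{(u\otimes u,u):u\in\fB\}$,
relative to the hyperplane $\{(M,m):M\text{ symmetric},\ \tr M=-1\}$. For an open interval
$J\subset I$, set
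\[
\cU(J,\fB):=\{(wM+p\,\eta,\ Nm):\ \rho\in J,\ (M,m)\in\mathcal C(\fB)\}.
\]
The trace of $wM+p\,\eta$ is $\tau(\rho):=d\,p(\rho)-\rho$, and $\tau'\ne0$ by
\eqref{eos}. Hence $(\rho,M,m)$ are local coordinates on the space of all pairs
$(T,S)$, and $\cU(J,\fB)$ is open. The elements of the Lorentz invariant set
$\cU:=\cU(I,\Hy)$ are called \emph{strict}. A strict state has a well-defined
density $\tau^{-1}(\tr T)$. Every compact subset of $\cU$ lies in some
$\cU(J,\fB)$ with $J\Subset I$ and $\fB$ bounded.

Let $Z_\delta(\rho,v)$ be the average of $Z(\rho,\cdot)$ over the ball
$\fB(v,\delta)$. By isotropy,
\begin{equation}\label{smear}
Z_\delta(\rho,v)=\big(w(1+(d+1)\omega_\delta)\,v\otimes v+(p+\omega_\delta w)\eta,\
m_\delta Nv\big),
\end{equation}
where $\omega_\delta>0$, and $(\omega_\delta,m_\delta)\to(0,1)$ as $\delta\to0$. A
polynomial of degree at most two that vanishes on an open subset of $\Hy$ is a multiple of
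$u\cdot u+1$. Therefore the average of $(u\otimes u,u)$ lies on no supporting hyperplane of
$\mathcal C(\fB(v,\delta))$, and
\begin{equation}\label{smear2}
Z_\delta(\rho,v)\in\cU(J,\fB(v,\delta))\qquad\text{for }\rho\in J .
\end{equation}

We write $G'$ and $\Ric'$ for the linearizations of $G$ and $\Ric$ at $\eta$. They
are also the principal parts of $G$ and $\Ric$ in an orthonormal frame. The tensor
$G'(h)$ is always symmetric and divergence-free. For a constant symmetric tensor $B$
and a linear function $\ell$ with $\nu=d\ell$,
\begin{equation}\label{ric}
\Ric'(B\ell^2)=2\,\nu\odot B\nu-|\nu|^2B-(\tr B)\,\nu\otimes\nu .
\end{equation}
Consequently, if $\nu$ is spacelike and $T\nu=0$, then
\begin{equation}\label{inv}
G'(B\ell^2)=T\qquad\text{for}\qquad
B=-\frac1{|\nu|^2}\Big(T-\frac{\tr T}{d-1}\Big(\eta-\frac{\nu\otimes\nu}{|\nu|^2}\Big)\Big).
\end{equation}

\section{Constant Coefficient Problem}\label{sec:const}

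In this section $(t,y,x^1,\dots,x^{d-1})$ are inertial coordinates. Tensors with
only $x$-components are called \emph{tangential}. Consider two pure states
\begin{equation}\label{states}
Z_0=Z(\rho_0,u_-),\qquad Z_4=Z(\rho_0,u_+),\qquad u_\pm^y=0,\quad u_+\ne u_- .
\end{equation}

\subsection{The Relaxed Riemann Problem}

\begin{definition}
A \emph{fan} for \eqref{states} consists of speeds $-1<s_1<s_2<s_3<s_4<1$ and strict
states $Z_j=(T_j,S_j)$, $j=1,2,3$, such that, with $\nu_j=dy-s_j\,dt$,
\begin{equation}\label{fan}
(T_j-T_{j-1})\nu_j=0,\qquad (S_j-S_{j-1})\cdot\nu_j>0\qquad (j=1,\dots,4).
\end{equation}
\end{definition}

\begin{proposition}\label{prop:fan}
Let $(\rho_0,u_+,u_-)$ range over a compact set of data \eqref{states}. There is
$\ve_0>0$ such that a fan exists for every $\ve\in(0,\ve_0)$. It depends smoothly on
$(\ve,\rho_0,u_\pm)$ and is equivariant under orthogonal maps of $x$. Its
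densities satisfy $\rho_2<\rho_0<\min(\rho_1,\rho_3)$, and $\rho_1,\rho_3\to\rho_0$
as $\ve\to0$.
\end{proposition}

\begin{proof}
We use three small constants, fixed in the order $\delta,\kappa,\ve$. All objects
are given by smooth equivariant formulas, and all smallness conditions are uniform on
the compact set. We write $p_0,w_0,N_0$ for the values at $\rho_0$, and
$\gamma_\pm=u_\pm^t$. The proof has five steps.

\smallskip\noindent{\bf 1.} \emph{The target for the middle state.}
Let $\chi=-u_+\cdot u_->1$, let $C=\sqrt{(1+\chi)/2}$, and let
$\bar u=(u_++u_-)/(2C)\in\Hy$. For small $\delta$ there is a unique $\bar\rho<\rho_0$
near $\rho_0$ with $p(\bar\rho)+\omega_\delta w(\bar\rho)=p_0$. By \eqref{smear},
\[
(\bar T,\bar S):=Z_\delta(\bar\rho,\bar u)
=(\bar w\,\bar u\otimes\bar u+p_0\eta,\ \bar N\bar u),
\]
where $(\bar w,\bar N)\to(w_0,N_0)$ as $\delta\to0$. Put
$\alpha_\pm=\bar w\,\bar u^t/(2Cw_0\gamma_\pm)>0$, so that
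\begin{equation}\label{alpha}
w_0(\alpha_+\gamma_+u_++\alpha_-\gamma_-u_-)=\bar w\,\bar u^t\,\bar u .
\end{equation}
Writing $u_\pm=\gamma_\pm(1,v_\pm)$, we have
$2\chi\gamma_+\gamma_--\gamma_+^2-\gamma_-^2=\gamma_+^2\gamma_-^2|v_+-v_-|^2>0$.
Hence, as $\delta\to0$,
\begin{gather*}
\alpha_++\alpha_-\to\frac{(\gamma_++\gamma_-)^2}{2(1+\chi)\gamma_+\gamma_-}<1,\\
\Theta:=\bar S^t-N_0(\alpha_+\gamma_++\alpha_-\gamma_-)\to N_0\bar u^t(1-C^{-1})>0 .
\end{gather*}
We fix $\delta$ so that $\alpha_++\alpha_-<1$ and $\Theta>0$.

\smallskip\noindent{\bf 2.} \emph{The outer wave, to first order.}
We treat the right side and drop the indices $+$ and $0$. For $\nu=dy-s\,dt$, put
$a=\nu\cdot u=-s\gamma$ and
\[
D(s)=(1-c^2)a^2-c^2|\nu|^2 .
\]
This function is increasing for $s>0$ and has a simple zero $s_*\in(0,1)$, the speed of
sound in the direction $y$. We take $s=s_*+\kappa$.

Let $v_f=\cosh R\,\p_t+\sinh R\,\p_y$. Fix $R$ so large that $b:=\nu\cdot u'$ has a
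positive lower bound for $u'\in\fB(v_f,1)$ and all small $\kappa$. Denote the average over this
ball by $\langle\cdot\rangle$. For $\dot u\perp u$ and $\theta>0$, consider
\begin{equation}\label{path}
Z(\ve)=(1-\ve\theta)\,Z\big(\rho+\ve\dot\rho,\exp_u(\ve\dot u)\big)
+\ve\theta\,\big\langle Z(\rho+\ve\dot\rho,u')\big\rangle ,
\end{equation}
and let $(\dot T,\dot S)$ be its derivative at $\ve=0$. Choose $\dot\rho=c^{-2}$, so that
$\dot p=1$. With $f=\langle bu'\rangle-au$, the equation $\dot T\nu=0$ reads
\[
(\dot\rho+1)a\,u+w\,a\,\dot u+w(\nu\cdot\dot u)\,u+\nu+\theta wf=0 .
\]
If $\Pi$ is the projection onto $u^\perp$, this is equivalent to
\begin{equation}\label{lin}
w\,a\,\dot u=-\Pi(\nu+\theta wf),\qquad
w\,\nu\cdot\dot u=-a\dot\rho+\theta w\,f\cdot u .
\end{equation}
The first equation defines $\dot u$. The second then becomes
\[
c^{-2}D(s)=\theta w\,(f\cdot\nu+2a\,f\cdot u)
=\theta w\,\big(a^2+\langle b^2+2ab\,u\cdot u'\rangle\big).
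\]
The last factor is positive, since $a<0<b$ and $u\cdot u'<-1$. This defines $\theta>0$,
and $\theta$ is comparable to $\kappa$. By \eqref{lin} and $N'=N/w$,
\begin{equation}\label{ent}
\dot S\cdot\nu=\theta N\big(f\cdot u+\langle b\rangle-a\big)
=\theta N\langle b\,(1+u\cdot u')\rangle<0 .
\end{equation}
We have $\dot T^{yy}=1+O(\kappa)$, and we divide $(\dot\rho,\dot u,\theta)$ by this
number. The first equation in \eqref{lin} gives $\dot u^y=\gamma V+O(\kappa)$ with
$V=(ws_*\gamma^2)^{-1}>0$. Thus
\begin{equation}\label{flux}
\dot T^{yy}=1,\qquad \dot T^{y\beta}=Vw\gamma u^\beta+O(\kappa)\quad(\beta\ne y),\qquad
\dot S^y=VN\gamma+O(\kappa).
\end{equation}

\smallskip\noindent{\bf 3.} \emph{The outer states.}
Put $s_4=s$. The error $e=(T(\ve)-T_4)\nu$ is $O(\ve^2)$. We obtain $Z_3$ from
$Z(\ve)$ by subtracting
$|\nu|^{-2}\big(2e\odot\nu-|\nu|^{-2}(e\cdot\nu)\nu\otimes\nu\big)$ from the stress.
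Then $(T_4-T_3)\nu_4=0$. By \eqref{ent}, $(S_4-S_3)\cdot\nu_4>0$ for $\ve\ll\kappa$.

By \eqref{smear2} and the convexity of $\mathcal C(\Hy)$, the set $\cU$ contains a ball
around $Z(\ve)$ of radius comparable to $\ve\theta$. Hence $Z_3$ is strict for
$\ve\ll\kappa$, and remains so after any further change of size $O(\ve^2)$. Its density is
$\rho_0+\ve\dot\rho+O(\ve^2)$.

Reflection in $y$ gives $s_1<0$ and $Z_1$ on the left. We write $V_\pm>0$ for the two
values of $V$. On the left, \eqref{flux} holds with $-V_-$ in place of $V$.

\smallskip\noindent{\bf 4.} \emph{The middle stress.} Define
\[
\sigma=\frac{V_++V_-}{1-\alpha_+-\alpha_-},\qquad
s_3=\ve(\alpha_+\sigma+V_+),\qquad s_2=-\ve(\alpha_-\sigma+V_-),
\]
so that $s_3-s_2=\ve\sigma$. Let $F_+=T_3\nu_3$ and $F_-=T_1\nu_2$. The conditions
$T_2\nu_3=F_+$ and $T_2\nu_2=F_-$ say that
\begin{equation}\label{mid}
T_2^{t\beta}=\frac{F_-^\beta-F_+^\beta}{\ve\sigma},\qquad
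T_2^{y\beta}=\frac{s_3F_-^\beta-s_2F_+^\beta}{\ve\sigma}.
\end{equation}
These formulas are consistent with $T_2^{ty}=T_2^{yt}$ exactly when
\begin{equation}\label{sym}
F_-^y-s_3F_-^t=F_+^y-s_2F_+^t .
\end{equation}
By \eqref{flux}, both sides equal $p_0+\ve+O(\ve^2)$. Adding $r\,X\otimes X$ to $T_3$, with
$X=\p_t+s_4\p_y$, does not change $T_3\nu_4$, and it changes the right side of
\eqref{sym} by $r(s_4-s_3)(s_4-s_2)$. We thus achieve \eqref{sym} with $r=O(\ve^2)$.

For $\beta\ne y$, \eqref{flux} gives
\[
F_+^\beta=-\ve\sigma w_0\alpha_+\gamma_+u_+^\beta-s_3p_0\eta^{t\beta}+O(\ve\kappa+\ve^2),\quad
F_-^\beta=\ve\sigma w_0\alpha_-\gamma_-u_-^\beta-s_2p_0\eta^{t\beta}+O(\ve\kappa+\ve^2).
\]
Define $T_2$ by \eqref{mid}, with the same tangential block as $\bar T$. Then
\eqref{alpha} yields $T_2^{t\beta}=\bar T^{t\beta}+O(\kappa+\ve)$ for $\beta\ne y$. Also
$T_2^{y\beta}=p_0\eta^{y\beta}+O(\ve)$ for all $\beta$. Hence $T_2=\bar T+O(\kappa+\ve)$.

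\smallskip\noindent{\bf 5.} \emph{The middle entropy current.}
Let $\phi_+=S_3\cdot\nu_3$ and $\phi_-=S_1\cdot\nu_2$. By \eqref{flux},
\[
\phi_\pm=\mp\ve\sigma N_0\alpha_\pm\gamma_\pm+O(\ve\kappa+\ve^2).
\]
Let $S_2$ agree with $\bar S$ except for the component
$S_2^y=\frac12\big(\phi_++\phi_-+(s_2+s_3)\bar S^t\big)=O(\ve)$. Then
\[
(S_3-S_2)\cdot\nu_3=(S_2-S_1)\cdot\nu_2
=\tfrac12(\phi_+-\phi_-+\ve\sigma\bar S^t)
=\tfrac12\ve\sigma\big(\Theta+O(\kappa+\ve)\big).
\]
For small $\kappa$ and $\ve\ll\kappa$ this is positive. Moreover $Z_2$ is then so close to the
strict state $(\bar T,\bar S)$ that it is strict and has density less than $\rho_0$.
\end{proof}

\subsection{Quadratic Metrics}

The next lemma identifies the obstruction to realizing a fan by a metric. Let
$\ell_j=y-s_jt$. Since the four speeds are distinct, the cubes $\ell_j^3$ form a basis
of the cubic forms in $(t,y)$.

\begin{lemma}\label{lem:quad}
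Let $Q$ be a symmetric tensor whose entries are quadratic forms in $(t,y)$. Then
$G'(Q)=0$ if and only if
\begin{equation}\label{ker}
Q=a^+(y-t)^2-a^-(y+t)^2+\sum_{j=1}^4(c_j\odot\nu_j)\,\ell_j^2
\end{equation}
for some vectors $c_j$ and trace-free tangential symmetric tensors $a^\pm$. The
representation is unique.
\end{lemma}

\begin{proof}
Each term of \eqref{ker} has $\Ric'=0$ by \eqref{ric}. For the converse, let $i,l$
denote indices in $\{t,y\}$, and let $A,B$ denote tangential indices. Then
\[
\Ric'_{AB}=-\tfrac12\Box Q_{AB},\qquad
\Ric'_{iA}=\tfrac12\p^l(\p_iQ_{lA}-\p_lQ_{iA}),\qquad
\Ric'_{il}=K\eta_{il}-\tfrac12\p_i\p_lQ^A{}_A,
\]
where $K$ is the linearized Gauss curvature of the block $(Q_{il})$. Suppose that these
vanish. The first equation gives $Q_{AB}=a^+_{AB}(y-t)^2-a^-_{AB}(y+t)^2$. The trace of
the third gives $K=0$, and then $\tr a^\pm=0$. By the second, the linear function
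$\p_tQ_{yA}-\p_yQ_{tA}$ is constant, hence zero.

It follows that $Q_{iA}=\p_iX_A$ and, since $K=0$, that $Q_{il}=\p_iX_l+\p_lX_i$, where
the $X_\alpha$ are cubic forms in $(t,y)$. Expanding $X=\frac16\sum c_j\ell_j^3$ gives
\eqref{ker}. The tangential block of $Q$ determines $a^\pm$. The $c_j$ are unique because a
Killing field of $\eta$ is affine.
\end{proof}

\section{Gravitational Fronts}\label{sec:front}

We now show that the tensors $a^\pm$ can be carried by exact solutions. We write
$U=(\rho,v)$ for the fluid variables, and call a function \emph{flat} on a set if it
vanishes there to infinite order.

We use the following standard facts \cite[Chapters VI and IX]{CB}. Smooth data that
satisfy the constraints have a smooth development. Given a background metric $g^\circ$
with connection $\nabla^\circ$, set
\begin{gather*}
H_\gamma=g^{\alpha\beta}\big(\nabla^\circ_\alpha g_{\beta\gamma}
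-\tfrac12\nabla^\circ_\gamma g_{\alpha\beta}\big),\\
\mathcal E_{\alpha\beta}=\Ric_{\alpha\beta}-\nabla_{(\alpha}H_{\beta)}
-T_{\alpha\beta}+\frac{\tr T}{d-1}g_{\alpha\beta},\qquad
\mathcal F^\beta=\nabla_\alpha T^{\alpha\beta}.
\end{gather*}
The principal part of $\mathcal E$ is
$-\frac12g^{\mu\nu}\nabla^\circ_\mu\nabla^\circ_\nu g$. The reduced system
$(\mathcal E,\mathcal F)=0$ is quasilinear and symmetrizable hyperbolic. With smooth data
and smooth source terms it has a local smooth solution, which is unique in domains of
dependence defined by the light cones. By the Bianchi identity,
\begin{equation}\label{bianchi}
\Box_gH+\Ric(H)=\text{a linear expression in $\nabla\mathcal E$ and $\mathcal F$}.
\end{equation}
If $\mathcal E=0$, and if the constraints and $H=0$ hold on an open part of the initial slice, then
$\nabla H=0$ there.

Let $y$ be a collar coordinate of $\Gamma$ in $\Sigma$ such that $\p_y$ is the unit
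normal on $\Gamma$ and $y>0$ in $\Sigma^+$. Near $\Gamma$, we use coordinates $(t,y,q)$ with
$q\in\Gamma$.

\begin{lemma}\label{lem:front}
Let $(g^\circ,U^\circ)$ be a smooth solution of the Einstein--Euler equations near
$\Gamma$. Let $z$ solve $g^\circ(\nabla z,\nabla z)=0$ with $\p_tz>0$, and with $z=y$ or $z=-y$
on $\Sigma$. Let $a$ be a smooth trace-free symmetric tensor on $\Gamma$. Then there is a
smooth pair
\[
(g,U)=(g^\circ+z^2\varphi,\ U^\circ+z^2\psi),\qquad \varphi|_\Gamma=a,
\]
defined near $\Gamma$ in $\{t\ge0\}$, which solves the Einstein--Euler equations in
$\{z\ge0\}$.
\end{lemma}

\begin{proof}
Let $\mathcal N=\{z=0\}$ and $L=\nabla^\circ z$. The field $L$ is tangent to $\mathcal N$ and
transversal to $\Gamma$. We divide the proof into three steps.

\smallskip\noindent{\bf 1.} \emph{A formal solution.}
Suppose that $(g,U)=(g^\circ,U^\circ)+O(z^2)$ and $(\mathcal E,\mathcal F)=O(z^{m-1})$, where
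$m\ge2$. Add $z^m(\varphi_m,\psi_m)$ to $(g,U)$. Since $g^{-1}(dz,dz)=O(z^2)$, the changes
in $\mathcal E$, $\mathcal F$, and $H$ are, up to $O(z^m)$,
\[
-mz^{m-1}(\nabla^\circ_L\varphi_m+\mathcal B\varphi_m),\qquad
mz^{m-1}(\mathcal A\psi_m+\mathcal B'\varphi_m),\qquad
mz^{m-1}\big(\varphi_m(L,\cdot)-\tfrac12(\tr\varphi_m)\,dz\big).
\]
Here $\mathcal B$ and $\mathcal B'$ are smooth linear maps, and $\mathcal A$ is the symbol of the
Euler equations at $dz$. It is invertible, because $dz$ is null and $c<1$.

We can therefore achieve $(\mathcal E,\mathcal F)=O(z^m)$ by solving a linear transport equation
for $\varphi_m$ along $\mathcal N$ and then an algebraic equation for $\psi_m$. The value
$\varphi_m|_\Gamma$ is free. We start from $(g^\circ,U^\circ)$ with $m=2$ and
$\varphi_2|_\Gamma=a$. As $a$ is tangential and trace-free, this gives $\p_yH=0$ on $\Gamma$.
For $m\ge3$, we choose $\varphi_m|_\Gamma$ so that $\p_y^{m-1}H=0$ on $\Gamma$. This is possible
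because $\varphi\mapsto\varphi(L,\cdot)-\frac12(\tr\varphi)\,dz$ is onto.

Borel's lemma now gives a smooth pair $(g_1,U_1)$ of the required form. Its residuals
$(\mathcal E_1,\mathcal F_1)$ are flat on $\mathcal N$, and $\p_y^jH=0$ on $\Gamma$ for all $j\ge0$.

\smallskip\noindent{\bf 2.} \emph{The gauge condition.}
For $g_1$ we have $H=O(z)$. Suppose that $H=z^jH_j$ with $j\ge1$. Then $H_j=0$ on $\Gamma$. The
coefficient of $z^{j-1}$ in \eqref{bianchi} is a homogeneous linear transport equation for
$H_j$ along $\mathcal N$. Thus $H_j=0$ on $\mathcal N$, and $H=O(z^{j+1})$. Hence $H$ is flat on
$\mathcal N$, and so is $G(g_1)-T(g_1,U_1)$.

\smallskip\noindent{\bf 3.} \emph{An exact solution.}
We modify the Cauchy data of $(g_1,U_1)$ on $\Sigma\cap\{z\ge0\}$. First we change
$\p_tg_{t\alpha}$ so that $H=0$ there. This is an invertible linear problem, and it does not affect the
induced metric or the second fundamental form. Then we change $U$ so that the constraints hold,
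using the local invertibility of $U\mapsto T(n,\cdot)$. By Step 2, both changes are flat on
$\Gamma$. The modified data are therefore smooth across $\Gamma$.

With these data we solve
\[
(\mathcal E,\mathcal F)=\mathbf 1_{\{z<0\}}(\mathcal E_1,\mathcal F_1),
\]
whose right side is smooth. The hypersurface $\mathcal N$ is null for $g_1$. By uniqueness in the
domain of dependence, $(g,U)=(g_1,U_1)$ in $\{t\ge0,\ z\le0\}$. So $(g,U)$ has the required form,
and its gauge field $H$ is flat on $\mathcal N$. The smooth field $\mathbf 1_{\{z\ge0\}}H$ solves the
homogeneous equation \eqref{bianchi} with zero Cauchy data. It vanishes near $\Gamma$, and the
lemma follows.
\end{proof}

\section{Construction of the Subsolution}\label{sec:sub}

Fix $q\in\Gamma$. By \eqref{sheet}, the velocities $v^\pm$ have the same normal component at $q$.
After a boost in the plane normal to $\Gamma$, the two states have the form \eqref{states}.
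Proposition~\ref{prop:fan} then gives a fan in the tangent space at $q$, which depends smoothly on
$q$. Its four fronts are timelike hyperplanes containing $T_q\Gamma$. In the coordinates $(t,y,q)$
they are tangent to the hypersurfaces
\[
\ell_j:=y-s_j(q)t=0,\qquad s_1<s_2<s_3<s_4,
\]
with new values of $s_j$. The relations \eqref{fan} hold with $\nu_j=d\ell_j|_\Gamma$. We define the
\emph{cells}
\[
\Omega_j=\{0<t<t_0,\ \ell_{j+1}<0<\ell_j\},\qquad j=1,2,3 .
\]
The closure of their union is the \emph{wedge}. It is convenient to use the vector density
$\fS=\sqrt{|\det g|}\,S$, whose divergence does not involve the metric.

\subsection{The Self-Gravitating Case}

\begin{proposition}\label{prop:sub}
Let a vortex sheet datum and a smooth family of fans over $\Gamma$ be given. For small $t_0$, there are a
$C^{1,1}$ metric $g_0$ and a piecewise smooth vector density $\fS_0$ on $[0,t_0]\times\Sigma$ with the
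following properties.
\begin{itemize}
\item[\rm(i)] The metric $g_0$ induces $(\bar g,k)$. Outside the wedge, it is the metric of a solution of
the Einstein--Euler equations that attains the fluid data and has entropy density $\fS_0$. This solution
is smooth except on the two null hypersurfaces issuing from $\Gamma$.
\item[\rm(ii)] On each $\overline{\Omega_j}$, the pair $(G(g_0),\fS_0/\sqrt{|\det g_0|})$ is smooth and
strict, and it equals $Z_j$ on $\Gamma$.
\item[\rm(iii)] $\dive\fS_0\ge0$ in distributions.
\end{itemize}
\end{proposition}

\begin{proof}
{\bf 1.} \emph{The two smooth solutions.}
Extend $(\bar g,k)$ smoothly from $\overline{\Sigma^\pm}$ to a neighborhood. Extend the fluid data by
solving the constraints for $U$. Let $(g^\pm,U^\pm)$ be the smooth developments, written in Gaussian
coordinates, $g^\pm=-dt^2+\bar g^\pm(t)$. Since $\bar g$ is $C^1$ and $k$ is continuous, $g^+-g^-$ vanishes
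on $\Gamma$ together with its first derivatives. Let $h_q(t,y)$ be its quadratic Taylor polynomial at $q$.
The second derivatives enter $G$ linearly, so
\[
G'(h_q)=T_4-T_0 .
\]

\smallskip\noindent{\bf 2.} \emph{Matching to second order.}
By \eqref{fan} and \eqref{inv}, there are tensors $B_j^0(q)$ with $G'(B_j^0\ell_j^2)=T_j-T_{j-1}$. Apply
Lemma~\ref{lem:quad} to $Q=\sum B_j^0\ell_j^2-h_q$, and put $B_j=B_j^0-c_j\odot\nu_j$. Then
\begin{equation}\label{match}
\sum_{j=1}^4B_j\ell_j^2=h_q+a^+(y-t)^2-a^-(y+t)^2,\qquad G'(B_j\ell_j^2)=T_j-T_{j-1}.
\end{equation}
By the uniqueness in Lemma~\ref{lem:quad}, the tensors $B_j$ and $a^\pm$ are smooth in $q$.

Let $z_\pm$ be the optical function of $g^\pm$ with $z_\pm=\mp y$ on $\Sigma$ and $\p_tz_\pm>0$. Then
$z_\pm=t\mp y+O(t^2+y^2)$. Lemma~\ref{lem:front}, applied to $(g^\pm,U^\pm)$, $z_\pm$, and $a^\pm$, gives
pairs $(\hat g^\pm,\hat U^\pm)$. By \eqref{match}, the tensor $\hat g^+-\hat g^--\sum B_j\ell_j^2$ is
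$O(|t|^3+|y|^3)$. Taylor's formula writes it as $\sum D_j\ell_j^3$ with smooth $D_j$. Hence
\begin{equation}\label{split}
\hat g^+=\hat g^-+\sum_{j=1}^4C_j\ell_j^2,\qquad C_j:=B_j+\ell_jD_j .
\end{equation}

\smallskip\noindent{\bf 3.} \emph{The metric.}
Between the two null hypersurfaces, that is, in $\{z_+\ge0,\ z_-\ge0\}$, set
\[
g_0=\hat g^-+\sum_{j=1}^4C_j\,\max(\ell_j,0)^2 .
\]
On the two remaining regions set $g_0=g^\pm$. The fronts are timelike, so for small $t_0$ the wedge lies
between the null hypersurfaces. By \eqref{split}, $g_0=\hat g^\pm$ between the wedge and $\{z_\pm=0\}$.
Since $\hat g^\pm-g^\pm=O(z_\pm^2)$, the metric $g_0$ is $C^{1,1}$. With the fluid variables $U^\pm$ and
$\hat U^\pm$, it satisfies (i). It is smooth on $\overline{\Omega_j}$, and \eqref{match} shows that its
Einstein tensor there takes the value
\[
T_0+\sum_{i\le j}(T_i-T_{i-1})=T_j\qquad\text{on }\Gamma .
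\]

\smallskip\noindent{\bf 4.} \emph{The entropy current.}
Outside the wedge, $\fS_0$ is prescribed by (i). It is divergence-free there, being continuous across the
null hypersurfaces. For each $j$, choose a smooth vector density near $\Gamma$ that represents $S_j$ on
$\Gamma$. Make it divergence-free by integrating its time component from $t=0$, and let $\fS_0$ be its
restriction to $\Omega_j$. Then $\dive\fS_0$ is carried by the four fronts. Its density on each front is
continuous, and it is positive on $\Gamma$ by \eqref{fan}. This gives (iii) for small $t_0$. Property (ii)
holds for small $t_0$ because $\cU$ is open.
\end{proof}

\subsection{The Minkowskian Case}

Here we take $y=x_d-\varphi_0(x')$ and $q=x'$. The fans are constant for large $|q|$.

\begin{proposition}\label{prop:subM}
Under the hypotheses of Theorem~\ref{thm2}, for small $t_0$ there is a piecewise smooth pair
$(T_*,S_*)$ on $[0,t_0]\times\R^d$, with $T_*$ symmetric, that satisfies \eqref{RE}. Outside the wedge it
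is a smooth solution attaining the data. On each $\overline{\Omega_j}$ it is smooth, takes values in a
compact subset of $\cU$, and equals $Z_j$ on $\Gamma$.
\end{proposition}

\begin{proof}
Extend the data from each side to smooth data on $\R^d$ that are constant outside a compact set. The
relativistic Euler equations are symmetrizable hyperbolic \cite{MU}. We thus obtain smooth solutions with
stress tensors $T^\pm$, which are constant outside a compact set. Let $B_j^0(q)$ be given by \eqref{inv} as
above. The symmetric tensor
\[
P=T^+-T^--\sum_jG'(B_j^0\ell_j^2)
\]
is divergence-free. It vanishes on $\Gamma$ and for large $|q|$. By Lemma~\ref{lem:pot},
$P=\mathcal L\Phi$ with $\Phi=O(|t|^3+|y|^3)$. We write $\Phi=\sum\Phi_j\ell_j^3$ and set
\[
T_*=T^-+\sum_{j=1}^4\Big(G'\big(B_j^0\max(\ell_j,0)^2\big)
+\mathcal L\big(\Phi_j\max(\ell_j,0)^3\big)\Big).
\]
This tensor is piecewise smooth, symmetric, and divergence-free. It equals $T^\pm$ on the two sides of the
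wedge. In $\Omega_j$ it takes the value $T_j$ on $\Gamma$. We define $S_*$ as in Step 4 above, with the
constant choice for large $|q|$.
\end{proof}

\section{Convex Integration}\label{sec:iter}

Let $O\subset\R^{1+d}$ be bounded and open. To a Lorentzian metric $g$ with spacelike slices we attach the
orthonormal frame formed by the future unit normal and the Gram--Schmidt basis of $\p_1,\dots,\p_d$. This
frame is a smooth function of the matrix $g$. For a pair $(g,\fS)$, let $Z$ be the frame components of
$(G(g),\fS/\sqrt{|\det g|})$. Let $W$ be the frame components of the array
$\p_\mu\p_\nu g_{\alpha\beta}$, and put $Y=(Z,W)$.

\begin{proposition}\label{prop:ci}
Let $(g_0,\fS_0)$ be smooth on $\overline O$, with $Z\in\cU(J,\fB)$ on $\overline O$ for some $J\Subset I$
and some bounded ball $\fB$. Then there are a $C^{1,1}$ metric $g$, arbitrarily close to $g_0$ in $C^1$, and
measurable $(\rho,u)$, with frame components in $\overline J\times\overline\fB$, such that:
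\begin{itemize}
\item[\rm(i)] $G(g)=T(\rho,u)$ almost everywhere in $O$;
\item[\rm(ii)] after extension by zero, $g-g_0$ is $C^{1,1}$ and $\sqrt{|\det g|}\,Nu-\fS_0$ is
divergence-free;
\item[\rm(iii)] $|\tau(\rho)-\tr G(g_0)|\le\dist(\cdot,\p O)$ almost everywhere.
\end{itemize}
Similarly, let $(T_*,S_*)$ be smooth on $\overline O$ with values in $\cU(J,\fB)$, and let $g=\eta$. Then
there is $(\rho,u)$ with values in $\overline J\times\overline\fB$ such that $T-T_*$ and $S-S_*$, extended
by zero, are divergence-free, and $|\tau(\rho)-\tr T_*|\le\dist(\cdot,\p O)$.
\end{proposition}

\subsection{The Admissible Set}

Let $\Lambda$ be the cone of all $(\bar T,\bar S,\bar W)$ for which there is a unit spacelike $\xi$ with
\begin{equation}\label{cone}
\bar T\xi=0,\qquad \tr\bar T=0,\qquad \bar S\cdot\xi=0,\qquad \bar W=-2\,\xi\otimes\xi\otimes\bar T .
\end{equation}
For a set $A$ of values of $Y$, let $A^{(0)}=A$. Let $A^{(m+1)}$ be the union of all segments, possibly
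degenerate, that have endpoints in $A^{(m)}$ and direction in $\Lambda$. Put $A^{lc}=\bigcup_mA^{(m)}$. If
$A$ is open, so are all these sets.

Let $\delta_0$ be the radius of $\fB$, and let $\delta_i=2^{-i}\delta_0$. Fix $R_0$ such that $|W|<R_0$ on
$\overline O$ for $g_0$. For constants $R_i$ to be chosen, define the open sets
\[
A_i=\bigcup_{\fB'}\ \cU(J,\fB')\times\{|W|<R_i\},
\]
where $\fB'$ runs over the balls in $\fB$ of radius at most $\delta_i$. Let $\mathcal K$ be the compact set
of pure states $Z(\rho,u)$ with $(\rho,u)\in\overline J\times\overline\fB$. On $A_i$ we have
$\dist(Z,\mathcal K)\le C\delta_i$.

\begin{lemma}\label{lem:in}
There is a bounded sequence $R_i$ such that $A_i\subset A_{i+1}^{lc}$ for all $i$.
\end{lemma}

\begin{proof}
Let $(Z,W)\in A_i$, with density $\rho$ and ball $\fB'$. The corresponding point of $\mathcal C(\fB')$ is
interior to the convex hull of finitely many points $(u_l\otimes u_l,u_l)$ with $u_l\in\fB'$. This persists
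when these points are moved slightly. Hence, for small $\delta\le\delta_{i+1}$,
\[
Z=\sum_l\vartheta_lZ^l,\qquad Z^l=Z_\delta(\rho,u_l),\qquad \fB(u_l,\delta)\subset\fB',
\]
with $\vartheta_l\ge0$ and $\sum\vartheta_l=1$. By Carath\'eodory's theorem, we may assume that there are at
most $n_0=n_0(d)$ terms.

By \eqref{smear}, the two components of $Z^l-Z^{l'}$ are multiples of $u_l\otimes u_l-u_{l'}\otimes u_{l'}$
and $u_l-u_{l'}$. Since $d\ge2$, there is a unit spacelike $\xi$ orthogonal to $u_l$ and $u_{l'}$. Its
components are bounded in terms of $\fB$. Thus $(Z^l-Z^{l'},\bar W)\in\Lambda$ for some $\bar W$ with
$|\bar W|\le C\delta_i$.

Transfer the weight $\vartheta_2$ to $Z^1$, or the weight $\vartheta_1$ to $Z^2$. This exhibits $(Z,W)$ as a
point of a $\Lambda$-segment whose endpoints are combinations of fewer states, and whose $W$-components
differ from $W$ by at most $C\delta_i$. After at most $n_0$ such splittings, all endpoints have the form
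$(Z^l,W')$ with $|W'|<R_i+n_0C\delta_i$. By \eqref{smear2}, they lie in $A_{i+1}$ if we set
$R_{i+1}=R_i+n_0C\delta_i$.
\end{proof}

It follows that $\cV:=\bigcup_iA_i^{lc}$ is an increasing union of open sets, and that it is bounded. The
initial pair has $Y\in A_0\subset\cV$ on $\overline O$.

\subsection{The Iterative Scheme}

Call $(g,\fS)$ a \emph{subsolution} if $Y\in\cV$ on $\overline O$, and if $g-g_0$ and $\fS-\fS_0$ belong to
$C_c^\infty(O)$ with $\dive(\fS-\fS_0)=0$.

\begin{lemma}\label{lem:step}
Let $(g,\fS)$ be a subsolution. Let $i,m\ge0$, let $\zeta>0$, and let $\mathcal T\subset L^2(O)$ be a finite
set. Then there is a subsolution $(g',\fS')$ such that
\begin{gather}
\big|\{Y'\in A_i^{(m)}\}\big|\ge\big|\{Y\in A_i^{(m+1)}\}\big|-\zeta,\label{gain}\\
\|g'-g\|_{C^1}\le\zeta,\qquad |\tr G(g')-\tr G(g)|\le\zeta\dist(\cdot,\p O),\qquad
\Big|\int_O(Z'-Z)\cdot\phi\,\Big|\le\zeta\quad(\phi\in\mathcal T).\label{small}
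\end{gather}
\end{lemma}

\begin{proof}
Let $x_0$ belong to the open set $O'=\{Y\in A_i^{(m+1)}\}$. Write
$Y(x_0)=\vartheta Y_1+(1-\vartheta)Y_2$ with $Y_1,Y_2\in A_i^{(m)}$ and
$\bar Y=Y_1-Y_2\in\Lambda$. The segment $[Y_1,Y_2]$ is a compact subset of $\cV$. Let $\xi,\bar T,\bar S$ be
as in \eqref{cone}. We convert them to constant coordinate tensors by the frame at $x_0$, and let
$\bar\fS$ be the constant density corresponding to $\bar S$.

Choose a smooth periodic function $F$ such that $f=F''$ takes values in $[-\vartheta,1-\vartheta]$ and equals
an endpoint of this interval outside a small fraction of each period. Choose a constant vector $e$ with
$\xi_\alpha e^\alpha=1$. Let $Q$ be a small cube centered at $x_0$. Let $\chi\in C_c^\infty(Q;[0,1])$ equal one
outside a small fraction of $Q$. With $\theta=\lambda\xi_\alpha x^\alpha$, set
\begin{equation}\label{wave}
g'_{\alpha\beta}=g_{\alpha\beta}-2\lambda^{-2}\chi F(\theta)\,\bar T_{\alpha\beta},\qquad
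\fS'^\alpha=\fS^\alpha+\p_\beta\Big(\lambda^{-1}\chi F'(\theta)
\big(\bar\fS^\alpha e^\beta-\bar\fS^\beta e^\alpha\big)\Big).
\end{equation}
Then $\dive(\fS'-\fS)=0$ and $\|g'-g\|_{C^1}=O(\lambda^{-1})$. Moreover,
\[
\p^2(g'-g)=\chi f(\theta)\bar W+O(\lambda^{-1}),\qquad
\fS'-\fS=\chi f(\theta)\bar\fS+O(\lambda^{-1}).
\]
The Einstein tensor is affine in $\p^2g$, with coefficients smooth in $(g,\p g)$. By \eqref{inv} and
\eqref{cone}, we obtain
\begin{equation}\label{exp}
Y'=Y+\chi f(\theta)\bar Y+O(\operatorname{diam}Q)+O(\lambda^{-1})\qquad\text{on }Q,
\end{equation}
where the constant in the first error term is independent of $\chi$ and $\lambda$.

For $Q$ small and then $\lambda$ large, $Y'$ stays as close as we wish to $[Y_1,Y_2]$, and hence in $\cV$. On
the set where $\chi=1$ and $f(\theta)$ is an endpoint, $Y'$ is close to $Y_1$ or $Y_2$, and hence in
$A_i^{(m)}$. This set fills all but an arbitrarily small fraction of $Q$. Since $\tr\bar T=0$, the change in
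$\tr G$ comes only from the error terms in \eqref{exp}. We can make these smaller than
$\zeta\dist(Q,\p O)$, and smaller than any prescribed constant.

By Vitali's theorem, finitely many disjoint cubes of this kind cover $O'$ up to a set of arbitrarily small
measure. We apply \eqref{wave} in each of them and obtain \eqref{gain}. As $f$ has mean zero, $f(\theta)$
tends weakly to zero when $\lambda\to\infty$. This gives the last estimate in \eqref{small}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ci}]
We construct subsolutions $(g_n,\fS_n)$ inductively. The set $Y_n(\overline O)$ is compact in $\cV$, so it
lies in $A_i^{(m)}$ for some $i>n$ and some $m$. Applying Lemma~\ref{lem:step} $m$ times, we obtain a
subsolution $(g_{n+1},\fS_{n+1})$ with $Y_{n+1}\in A_i$ outside a set of measure $2^{-n}$. For any fixed small
$\zeta_0>0$, we can also arrange that
\begin{gather*}
\|g_{n+1}-g_n\|_{C^1}\le2^{-n-1}\zeta_0,\qquad
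|\tr G(g_{n+1})-\tr G(g_n)|\le2^{-n-1}\dist(\cdot,\p O),\\
|(Z_{n+1}-Z_n,Z_l)_{L^2}|\le2^{-n}\qquad(l\le n).
\end{gather*}
Thus $g_n\to g$ in $C^1$. Since $\cV$ is bounded, the second derivatives of $g_n$ are uniformly bounded. Hence
$g-g_0$, extended by zero, is $C^{1,1}$, and $G(g_n)\to G(g)$ weakly-$*$ in $L^\infty$.

For $n'>n$,
\[
\Big|\,\|Z_{n'}-Z_n\|_{L^2}^2-\big(\|Z_{n'}\|_{L^2}^2-\|Z_n\|_{L^2}^2\big)\Big|
=2\,|(Z_{n'}-Z_n,Z_n)_{L^2}|\le2^{2-n}.
\]
So the bounded sequence $\|Z_n\|_{L^2}^2$ is increasing up to errors that tend to zero, and it converges. The
same estimate then shows that $Z_n$ converges strongly in $L^2$. Since $\dist(Z_n,\mathcal K)\to0$ in measure,
the limit belongs to $\mathcal K$ almost everywhere. It is therefore $Z(\rho,u)$ for measurable $(\rho,u)$.
Properties (i)--(iii) follow by passing to the limit.

In the Minkowskian case we keep $g=\eta$ and discard the variable $W$. In \eqref{wave}, we add
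$G'\big(-2\lambda^{-2}\chi F(\theta)\bar T\big)$ to the stress instead of changing the metric. This tensor is
symmetric, divergence-free, and equal to $\chi f(\theta)\bar T+O(\lambda^{-1})$. The rest of the proof is
unchanged.
\end{proof}

\subsection{Proof of Theorems \ref{thm1} and \ref{thm2}}

\begin{proof}[Proof of Theorem~\ref{thm1}]
{\bf 1.} \emph{Existence.}
For $\ve\in(0,\ve_0)$, take the fans of Proposition~\ref{prop:fan} and the pair $(g_0,\fS_0)$ of
Proposition~\ref{prop:sub}. Up to a null set, the cells are a finite disjoint union of open sets $O$, each
contained in one cell and relatively compact in one chart. Apply Proposition~\ref{prop:ci} in each of them.

The resulting metric is $C^{1,1}$, has the same initial data as $g_0$, and equals $g_0$ outside the wedge. It
satisfies $G(g)=T$ almost everywhere. The entropy density of the solution has the same divergence as $\fS_0$,
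which is nonnegative. The wedge meets the initial slice only in $\Gamma$, so the fluid data are attained. We
have obtained an admissible development with the stated regularity.

\smallskip\noindent{\bf 2.} \emph{Non-uniqueness.}
Fix $q\in\Gamma$. By Proposition~\ref{prop:ci}(iii), the density in $\Omega_j$ tends to $\rho_j(q)$ at $q$.
Outside the wedge it tends to $\rho_0(q)$. Hence
\begin{equation}\label{invariant}
\operatorname*{ess\,lim\,sup}_{x\to q}\rho(x)=\max\big(\rho_1(q),\rho_3(q)\big)=:\mu(\ve).
\end{equation}
The function $\mu$ is continuous, is greater than $\rho_0(q)$, and tends to $\rho_0(q)$ as $\ve\to0$. It
therefore takes uncountably many values.

A $C^2$ isometry between $C^{1,1}$ metrics is $C^{2,1}$, by the transformation law of the Christoffel symbols.
It thus preserves $\tr G=\tau(\rho)$ almost everywhere, and so it preserves $\rho$. Developments with different
values of $\mu$ are therefore not isometric. For some $t_0>0$, uncountably many of them are defined on
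$[0,t_0)$. This proves (a).

\smallskip\noindent{\bf 3.} \emph{The emitted wave.}
Let $d\ge3$, and fix $\ve$. Let $b$ be a small smooth trace-free symmetric tensor on $\Gamma$ with $b(q)\ne0$.
Replacing $T_2$ by $T_2+b$ gives another family of fans, since $b\nu_j=0$ and $\cU$ is open. By \eqref{inv}, the
tangential block of $\sum B_j\ell_j^2$ changes by
\[
b\,\Big(\frac{\ell_3^2}{1-s_3^2}-\frac{\ell_2^2}{1-s_2^2}\Big).
\]
Since $2\ell_j=(1-s_j)(y+t)+(1+s_j)(y-t)$, identity \eqref{match} shows that $a^+$ changes by
\[
\frac b4\Big(\frac{1+s_3}{1-s_3}-\frac{1+s_2}{1-s_2}\Big),
\]
which is not zero at $q$. Between the wedge and $\{z_+=0\}$, the metric is
$g^++a^+(t-y)^2+O(|t|^3+|y|^3)$. The limit of its curvature component $R_{tAtB}$ at $q$ is that of $g^+$ minus
$a^+_{AB}$. The two developments thus have different limits. Decreasing $t_0$ if necessary, we obtain (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
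Take $(T_*,S_*)$ from Proposition~\ref{prop:subM}. For a planar sheet between constant states, take instead the
piecewise constant fan itself, which satisfies \eqref{RE} for all $t>0$ by \eqref{fan}. Intersect the cells
with the cubes of a unit grid. Apply the Minkowskian case of Proposition~\ref{prop:ci} in each piece, with the
same $J$ and $\fB$. This gives an admissible solution that satisfies \eqref{invariant}. Varying $\ve$ as above
gives uncountably many.
\end{proof}

\appendix
\section{A Potential for Symmetric Conserved Tensors}\label{app}

For an array $\Phi^{\alpha\nu\beta\mu}$ on Minkowski spacetime that is antisymmetric in its first pair and in its
last pair of indices, define
\[
(\mathcal L\Phi)^{\alpha\beta}=\tfrac12\,\p_\mu\p_\nu
\big(\Phi^{\alpha\nu\beta\mu}+\Phi^{\beta\nu\alpha\mu}\big).
\]
This tensor is symmetric and divergence-free.

\begin{lemma}\label{lem:pot}
Let $P$ be smooth, symmetric, and divergence-free on $[0,t_0]\times\R^d$, and let it vanish on
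$\Gamma=\{t=y=0\}$. Then $P=\mathcal L\Phi$ for a smooth $\Phi$ that vanishes to third order on $\Gamma$. If
$P=0$ for large $|q|$, then so is $\Phi$.
\end{lemma}

\begin{proof}
A divergence-free vector field corresponds to a closed $d$-form. Its pullback to $\Gamma$ is zero, since
$\dim\Gamma=d-1$. The homotopy formula for the maps $(t,y,q)\mapsto(st,sy,q)$, $0\le s\le1$, provides a
primitive. This primitive vanishes on $\Gamma$ to one order more than the form, and it vanishes for large $|q|$
if the form does.

Applying this to each column of $P$, we obtain $P^{\alpha\beta}=\p_\mu A^{\alpha\mu\beta}$, where $A$ is
antisymmetric in $(\alpha,\mu)$ and vanishes to second order. Put
$C^{\mu\alpha\beta}=A^{\alpha\mu\beta}-A^{\beta\mu\alpha}$. The symmetry of $P$ gives
$\p_\mu C^{\mu\alpha\beta}=0$. Hence $C^{\mu\alpha\beta}=\p_\nu\Phi^{\mu\nu\alpha\beta}$, where $\Phi$ has the
required antisymmetries and vanishes to third order. Finally,
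\[
2A^{\alpha\mu\beta}=C^{\mu\alpha\beta}+C^{\alpha\beta\mu}+C^{\beta\alpha\mu},
\]
and applying $\p_\mu$ yields $P=\mathcal L\Phi$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{BMR} G.~Bodo, A.~Mignone, R.~Rosner, Kelvin--Helmholtz instability for relativistic fluids,
\emph{Phys. Rev. E} 70 (2004), 036304.

\bibitem{CSW} G.-Q.~G.~Chen, P.~Secchi, T.~Wang, Nonlinear stability of relativistic vortex sheets in
three-dimensional Minkowski spacetime, \emph{Arch. Ration. Mech. Anal.} 232 (2019), 591--695.

\bibitem{CDK} E.~Chiodaroli, C.~De Lellis, O.~Kreml, Global ill-posedness of the isentropic system of gas
dynamics, \emph{Comm. Pure Appl. Math.} 68 (2015), 1157--1190.

\bibitem{CB} Y.~Choquet-Bruhat, \emph{General Relativity and the Einstein Equations}, Oxford University
Press, 2009.

\bibitem{CBG} Y.~Choquet-Bruhat, R.~Geroch, Global aspects of the Cauchy problem in general relativity,
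\emph{Comm. Math. Phys.} 14 (1969), 329--335.

\bibitem{CS} J.-F.~Coulombel, P.~Secchi, Nonlinear compressible vortex sheets in two space dimensions,
\emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 41 (2008), 85--139.

\bibitem{DS1} C.~De Lellis, L.~Sz\'ekelyhidi Jr., The Euler equations as a differential inclusion,
\emph{Ann. of Math.} 170 (2009), 1417--1436.

\bibitem{DS2} C.~De Lellis, L.~Sz\'ekelyhidi Jr., On admissibility criteria for weak solutions of the Euler
equations, \emph{Arch. Ration. Mech. Anal.} 195 (2010), 225--260.

\bibitem{FM} J.~A.~Fejer, J.~W.~Miles, On the stability of a plane vortex sheet with respect to
three-dimensional disturbances, \emph{J. Fluid Mech.} 15 (1963), 335--336.

\bibitem{GK} B.~Gebhard, J.~J.~Kolumb\'an, On bounded two-dimensional globally dissipative Euler flows,
\emph{SIAM J. Math. Anal.} 54 (2022).

\bibitem{GT} J.~Groah, B.~Temple, Shock-wave solutions of the Einstein equations with perfect fluid sources:
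existence and consistency by a locally inertial Glimm scheme, \emph{Mem. Amer. Math. Soc.} 172 (2004).

\bibitem{Gr} M.~Gromov, \emph{Partial Differential Relations}, Springer, 1986.

\bibitem{Ho} K.~Horimoto, Non-uniqueness of admissible weak solutions to the two-dimensional barotropic
compressible Euler system with contact discontinuities, arXiv:2603.23921.

\bibitem{HL} C.~Huneau, J.~Luk, High-frequency solutions to the Einstein equations, arXiv:2404.07659.

\bibitem{KS} S.~G.~Krupa, L.~Sz\'ekelyhidi Jr., Contact discontinuities for 2-D isentropic Euler are unique in
1-D but wildly non-unique otherwise, \emph{Comm. Math. Phys.} 406 (2025).

\bibitem{LL} B.~Le Floch, P.~G.~LeFloch, Stability and instability of torus-symmetric Einstein spacetimes with
square-integrable connection, arXiv:2605.31585.

\bibitem{LR} P.~G.~LeFloch, A.~D.~Rendall, A global foliation of Einstein--Euler spacetimes with
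Gowdy-symmetry on $T^3$, \emph{Arch. Ration. Mech. Anal.} 201 (2011), 841--870.

\bibitem{MU} T.~Makino, S.~Ukai, Local smooth solutions of the relativistic Euler equation II,
\emph{Kodai Math. J.} 18 (1995), 365--375.

\bibitem{Ma} S.~Markfelder, A new convex integration approach for the compressible Euler equations and failure
of the local maximal dissipation criterion, \emph{Nonlinearity} 37 (2024), 115022.

\bibitem{MS} F.~Mengual, L.~Sz\'ekelyhidi Jr., Dissipative Euler flows for vortex sheet initial data without
distinguished sign, \emph{Comm. Pure Appl. Math.} 76 (2023), 163--221.

\bibitem{Miles} J.~W.~Miles, On the disturbed motion of a plane vortex sheet, \emph{J. Fluid Mech.} 4 (1958),
538--552.

\bibitem{MSv} S.~M\"uller, V.~\v Sver\'ak, Convex integration for Lipschitz mappings and counterexamples to
regularity, \emph{Ann. of Math.} 157 (2003), 715--742.

\bibitem{Re} A.~D.~Rendall, Reduction of the characteristic initial value problem to the Cauchy problem and its
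applications to the Einstein equations, \emph{Proc. Roy. Soc. London A} 427 (1990), 221--239.

\bibitem{ST} J.~Smoller, B.~Temple, Shock-wave solutions of the Einstein equations: the Oppenheimer--Snyder
model of gravitational collapse extended to the case of non-zero pressure, \emph{Arch. Ration. Mech. Anal.} 128
(1994), 249--297.

\bibitem{Sz} L.~Sz\'ekelyhidi Jr., Weak solutions to the incompressible Euler equations with vortex sheet
initial data, \emph{C. R. Math. Acad. Sci. Paris} 349 (2011), 1063--1066.

\end{thebibliography}
\end{document}
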